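\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Sp{\mathbb S^2}\def\d{\,\mathrm d}
\def\Q{\mathcal Q}\def\C{\mathcal C}\def\X{\mathcal X}\def\Y{\mathcal Y}
\def\LL{\mathscr L}\def\m{\mathsf m}
\def\sN{\mathsf N}\def\sF{\mathsf F}\def\sE{\mathsf E}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}\def\sgn{\operatorname{sgn}}

\title[Stability of the homogeneous cooling state]{Stability of the homogeneous cooling state of inelastic hard spheres for every restitution coefficient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Boltzmann equation for freely cooling inelastic hard spheres in dimension three, with constant restitution coefficient $\alpha\in(0,1)$. We prove that, for every $\alpha$, each radially symmetric homogeneous cooling state is exponentially stable in self-similar variables. The perturbations need not be radial, and they may depend on position in a small periodic box. Earlier stability theorems require $\alpha$ close to $1$. The proof makes no comparison with the elastic equation. It rests on a coercivity estimate for the linearised collision operator in $\dot H^{-3}$, obtained through the Radon and Mellin transforms, and on a maximum principle for radial perturbations.
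\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the large time behaviour of a gas of inelastic hard spheres that receives no energy from outside. Its distribution function $f(t,x,v)$ solves
\begin{equation}\label{BE}
\partial_tf+v\cdot\nabla_xf=\Q_\alpha(f,f),\qquad x\in\mathbb T_\Lambda=\R^3/(2\pi\Lambda\mathbb Z)^3,\quad v\in\R^3,
\end{equation}
where $\Q_\alpha$ is the hard-sphere collision operator with \emph{restitution coefficient} $\alpha\in(0,1)$, defined in Section \ref{sec:model}. Collisions conserve mass and momentum and dissipate energy.

\subsection{Setting of the problem}
Writing $f(t,x,v)=(1+t)^3g(\log(1+t),x,(1+t)v)$ turns \eqref{BE} into
\begin{equation}\label{SS}
\partial_tg+v\cdot\nabla_xg+\nabla_v\cdot(vg)=\Q_\alpha(g,g).
\end{equation}
The spatially homogeneous steady solutions of \eqref{SS} are the \emph{homogeneous cooling states}. In the theory of granular gases they take the place of the Maxwellian.

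\begin{theo}[{\cite[Theorem 1.1]{MM1}; see also \cite[Section 1.2]{MM2}}]
For every $\alpha\in(0,1)$ there is a positive, radially symmetric Schwartz function $G$ of unit mass such that
\begin{equation}\label{prof}
\Q_\alpha(G,G)=\nabla\cdot(vG).
\end{equation}
\end{theo}

We call any such $G$ a \emph{radial profile}. Ernst and Brito \cite{EB} conjectured that cooling states attract all spatially homogeneous solutions. For Maxwell molecules this was proved in \cite{BCT}. For hard spheres, Mischler and Mouhot \cite{MM2} proved uniqueness and stability for $\alpha$ close to $1$, and asked whether bifurcations occur for other values of $\alpha$. Alonso, Lods and Tristani \cite{ALT} treated the inhomogeneous equation in a nearly elastic regime. The same restriction appears for driven gases: see \cite{MM3,Tr} for diffusive forcing, and Ca\~nizo and Lods \cite{CL} for a particle bath.

The paper \cite{CL} is our starting point. There, as in the other works on hard spheres just quoted, the spectral gap of the linearised operator is inherited from the elastic one. Far from $\alpha=1$ this is not possible: the profile is not explicit, no $H$-theorem is known, and the linearised operator has no known symmetric structure. Dufty and Brey \cite{DB} identified its hydrodynamic eigenvalues, which in our units are $0$, $1$ and $-1$. Almost nothing was known about the rest of the spectrum \cite{BGM}, although granular hydrodynamics presupposes that it is stable.

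\subsection{Main result and strategy of proof}
Fix $q\ge4$. Let $\X=L^1(\langle v\rangle^q\d v)$ and $\Y=L^1(\langle v\rangle^{q+1}\d v)$, and let $\widehat\X$ be the subspace of $\X$ of functions with zero mass and momentum. The linearised operator is
\[
\LL h=\Q_\alpha(h,G)+\Q_\alpha(G,h)-\nabla\cdot(vh),\qquad \mathscr D(\LL)=\{h\in\Y:\nabla\cdot(vh)\in\X\}.
\]
For $h(x,v)=\sum_{\xi\in\Lambda^{-1}\mathbb Z^3}h_\xi(v)e^{i\xi\cdot x}$ we set $\|h\|_{\mathbb X}=\sum_\xi\|h_\xi\|_\X$, and we define $\mathbb Y$ likewise.

\begin{theo}\label{main}
Let $\alpha\in(0,1)$ be arbitrary and let $G$ be any radial profile. There are $\eta,\varepsilon,\Lambda_0,C>0$ with the following properties.
\begin{enumerate}
\item The spectrum of $\LL$ in $\{\Re\zeta>-\eta\}$ consists of the eigenvalues $0$ and $1$. They correspond to mass and momentum and have algebraic multiplicities $1$ and $3$. Moreover,
\[
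\|e^{t\LL}h\|_\X\le Ce^{-\eta t}\|h\|_\X\qquad(h\in\widehat\X,\ t\ge0).
\]
\item Let $\Lambda\le\Lambda_0$, and let $g_0\ge0$ have the same total mass and momentum as $G$, with $\|g_0-G\|_{\mathbb X}\le\varepsilon$. Then \eqref{SS} has exactly one global mild solution with datum $g_0$ such that
\[
\sup_{t\ge0}e^{\eta t}\|g(t)-G\|_{\mathbb X}+\int_0^\infty e^{\eta t}\|g(t)-G\|_{\mathbb Y}\d t\le C\|g_0-G\|_{\mathbb X}.
\]
This solution is nonnegative.
\end{enumerate}
\end{theo}

Thus no eigenvalue of $\LL$ on $\widehat\X$ reaches the imaginary axis, whatever the inelasticity. The spectral condition for a bifurcation from a radial profile, whether steady, oscillatory or symmetry-breaking, is never met. In the original variables, part (2) gives Haff's law with its exact constant, uniformly in $x$:
\[
\int f(t,x,v)|v|^2\d v=\frac1{(1+t)^2}\Big(\int G|v|^2\d v+O\big((1+t)^{-\eta}\big)\Big).
\]
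For homogeneous data $\Lambda$ plays no role. In general a bound on $\Lambda$ is expected to be necessary, because of the clustering instability \cite{GZ}.

The theorem is local. We do not prove the full Ernst--Brito conjecture, that is, uniqueness of the profile and attraction of all homogeneous solutions. The constants depend on $\alpha$, $q$ and $G$ and are not explicit.

The main task is to exclude eigenvalues with $\Re\zeta\ge0$. This is done in two steps.
\begin{enumerate}
\item \emph{Non-radial perturbations.} In $\dot H^{-3}$ the drift term produces growth at rate exactly $3/2$. The collision term is an average over the velocity $w$ of the partner. For fixed $w$ it is homogeneous about $w$, so spherical harmonics and the Mellin transform diagonalise it. We bound its quadratic form from below by a form that is affine in $w$ on half-spaces. After averaging, only the mean speed of $G$ remains, and we estimate it well enough to beat $3/2$.
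\item \emph{Radial perturbations.} After two integrations, the eigenvalue problem has a kernel whose negative part is small. The dilation mode of \cite{DB} is then a strict supersolution.
\end{enumerate}

Several tools are borrowed. Weak norms of this kind are standard for Maxwell molecules \cite{BCT}, and the conditional positivity of the kernel $|v-w|^3$ is used for aggregation models \cite{Lo}. Mellin analysis of homogeneous collision operators is classical in wave turbulence \cite{ZLF}. The passage from eigenvalues to semigroup decay follows the splitting method of \cite{GMM,CL}. The treatment of high spatial frequencies goes back to \cite{Uk}, and the Wiener algebra in $x$ is used as in \cite{DLSS}.

\subsection{Plan of the paper}
Section 2 describes the collision operator and estimates the mean speed of $G$. Section 3 contains the spectral analysis and Section 4 the nonlinear argument. Two explicit inequalities, which do not involve $G$, are proved in the appendices.

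\subsection{Notation}
The measure on $\Sp$ has total mass $1$. We write $\langle v\rangle=(1+|v|^2)^{1/2}$ and $a\vee b=\max(a,b)$, and $P_\ell$ is the Legendre polynomial. Throughout,
\begin{gather*}
\beta=\frac{1+\alpha}2,\qquad\gamma=1-\beta\in(0,\tfrac12),\qquad z=\frac{1-\gamma}{1+\gamma}\in(\tfrac13,1),\\
K=\frac2{1-\gamma^2},\qquad\kappa=Kz=\frac2{(1+\gamma)^2}=\frac{(1+z)^2}2,\qquad\theta=\min\Big\{\frac45,\frac7{15}+\gamma\Big\}.
\end{gather*}
We often use the following consequence of the Cauchy--Schwarz inequality:
\begin{equation}\label{elem}
\frac ax-\frac b{x+d}\ge-\frac{(\sqrt b-\sqrt a)_+^2}d\qquad(a,b,d,x>0).
\end{equation}

\section{Preliminary results}

\subsection{The kinetic model}\label{sec:model}
Let $u=v-w$, $v'=v+\frac\beta2(|u|\sigma-u)$ and $w'=v+w-v'$. The collision operator is defined by
\[
\int\Q_\alpha(f,g)\psi\d v=\iint f(v)g(w)|u|\int_{\Sp}\big(\psi(v')-\psi(v)\big)\d\sigma\d v\d w,
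\]
and $\Q_\alpha^+$ is the part containing $\psi(v')$. In terms of the impact direction $\omega$,
\begin{equation}\label{omega}
|u|\int_{\Sp}\psi(v')\d\sigma=2\int_{\Sp}|u\cdot\omega|\,\psi\big(v-\beta(u\cdot\omega)\omega\big)\d\omega .
\end{equation}
Set
\[
\C[\psi](v,w)=|u|\int_{\Sp}\big(\psi(v')+\psi(w')-\psi(v)-\psi(w)\big)\d\sigma .
\]
This vanishes for affine $\psi$, and $\C[|\cdot|^2]=-\beta\gamma|u|^3$. We have
\begin{equation}\label{weak}
\int\LL h\,\psi\d v=\int h\,v\cdot\nabla\psi\d v+\iint h(v)G(w)\,\C[\psi](v,w)\d v\d w .
\end{equation}
The collision frequency $\nu=G*|\cdot|$ is radial and satisfies $\nu(v)\ge\m\vee|v|$, where $\m=\int G|v|\d v$ is the mean speed. Applying $\partial_c$ at $c=1$ to the equation satisfied by $c^{-3}G(v/c)$ gives
\begin{equation}\label{dil}
\LL Z=-Z,\qquad Z=-\nabla\cdot(vG).
\end{equation}

\subsection{A posteriori estimates}
The next lemma is the only quantitative information on $G$ that we need.

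\begin{lemme}\label{lem:m}
Every radial profile satisfies $3/\theta<\m\le\sqrt2/(\beta\gamma)$.
\end{lemme}

\begin{proof}
Let $E=\int G|v|^2$. Testing \eqref{prof} with $|v|^2$ gives $4E=\beta\gamma\iint|u|^3GG\ge\beta\gamma(2E)^{3/2}$. Since $\m\le\sqrt E$, the upper bound follows.

For the lower bound set $k=5\theta/48\le1/12$ and $A_1^2=(1-\frac\beta2)|v|^2+\frac\beta2|w|^2$. We claim that
\begin{equation}\label{chord}
I:=\int_{\Sp}|v'|\d\sigma\ge A_1-k|u|^2/A_1 .
\end{equation}
We may take $A_1=1$. The velocity $v'$ is uniform on a sphere of radius $\rho=\beta|u|/2$ whose centre has modulus $c$, with $c^2+\rho^2/z=1$. Let $k'=(1-\sqrt{z/3})^2$. If $\rho\le c$, then $I=c+\rho^2/(3c)$, and by \eqref{elem}
\[
1-I=(1-c^2)\Big(\frac1{1+c}-\frac z{3c}\Big)\le\frac{k'\rho^2}z .
\]
If $\rho\ge c$, then $I=\rho+c^2/(3\rho)$ and $I+k'\rho^2/z$ is convex in $\rho$. At $\rho=c$ we have $\rho\ge1/2$, so its derivative there is $\frac2{3z}(3k'\rho-1+z)\ge\frac1{3z}(1-\sqrt{3z})^2\ge0$. Hence $1-I\le k'\rho^2/z$ in both cases. Finally,
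\[
\frac{12k'\rho^2}{z|u|^2}=\big(\sqrt{3(1-\gamma^2)}-\beta\big)^2\le\min\{1,\ 0.536+1.465\gamma-0.26\gamma^2\}\le12k,
\]
which proves \eqref{chord}. The same bound holds for $w'$, with $A_2$ obtained by exchanging $v$ and $w$.

We now average over the directions of $v$ and $w$. By homogeneity take $|v|=1+\epsilon$, $|w|=1-\epsilon$, so that $A_{1,2}^2=1\pm2\gamma\epsilon+\epsilon^2$. The averages of $|u|$ and $|u|^3$ are $\frac43\frac{1-\epsilon^3}{1-\epsilon^2}$ and $\frac{16}5\frac{1-\epsilon^5}{1-\epsilon^2}$. Also
\[
A_1+A_2\ge2+\tfrac34\epsilon^2-\tfrac9{64}\epsilon^4,\qquad A_1^{-1}+A_2^{-1}\le2-\tfrac14\epsilon^2 .
\]
Indeed, the worst case is $\gamma=1/2$, where $A_1A_2=\sqrt{1+\epsilon^2+\epsilon^4}\ge1+\epsilon^2/2$. The squares of the two left-hand sides are then at least $4+3\epsilon^2$ and at most $4-\epsilon^2$. As $k\le1/12$, the average of $\C[|\cdot|]+\frac{32}5k|v||w|$ is at least $\frac{16k}{5(1-\epsilon^2)}$ times
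\[
5(1-\epsilon^3)\big(\tfrac34\epsilon^2-\tfrac9{64}\epsilon^4\big)-(1-\epsilon^5)\big(2-\tfrac14\epsilon^2\big)+2(1-\epsilon^2)^2
=\tfrac{\epsilon^4}{64}(1-\epsilon)(83-29\epsilon-29\epsilon^2).
\]
This is positive for $0<\epsilon<1$. Testing \eqref{prof} with $|v|$ yields $\m=-\frac12\iint\C[|\cdot|]GG<\frac{16}5k\m^2=\theta\m^2/3$.
\end{proof}

\section{Spectral analysis of the linearised operator and its semigroup}

Since $\LL$ commutes with rotations, the spherical average of an eigenfunction and the remainder satisfy the same eigenvalue equation. We treat them separately.

\subsection{Non-radial eigenfunctions}
Let $a_\ell(s)=\int_0^1c^sP_\ell(c)\d c$. If $Y$ is a spherical harmonic of degree $\ell$ and $\Re s>0$, then \eqref{omega} and the Funk--Hecke formula give
\begin{equation}\label{symbol}
\C\big[|\cdot|^sY\big](v,0)=m_\ell(s)|v|^{s+1}Y(v/|v|),\qquad m_\ell(s)=g_\ell(s)+2\beta^sa_\ell(s+1)-1,
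\end{equation}
where
\[
g_\ell(s)=K\int_\gamma^1r^{s+1}P_\ell\Big(\frac{r^2+\gamma}{(1+\gamma)r}\Big)\d r .
\]
For real $\tau\ne0$ define the even function
\[
c_\ell(\tau)=-\frac1\tau\Im\Big[\frac{(s+1)a_\ell(s)}{a_\ell(s+1)}\,m_\ell(s)\Big]_{s=1+i\tau}.
\]
The following bound is proved in Appendix \ref{appA}.

\begin{propo}\label{prop:symbol}
There are $c_\pm(\tau)>0$ with $c_+c_-\ge\theta^2$ such that $c_\ell\ge c_+$ for all even $\ell$ and $c_\ell\ge c_-$ for all odd $\ell$.
\end{propo}

Let $h\in\widehat\X$ be real, and set
\[
U(n,p)=\int|p-n\cdot v|\,h(v)\d v=2\int(n\cdot v-p)_+\,h(v)\d v,\qquad n\in\Sp,\ p\in\R .
\]
Then $U(-n,-p)=U(n,p)$ and $|U|\le C\|h\|_\X\langle p\rangle^{-3}$. Moreover $\frac12\partial_p^2U$ is the Radon transform of $h$, so $U$ determines $h$. Two integrations by parts give
\begin{equation}\label{psi}
\psi(v):=\int_{\Sp}\int_\R|p-n\cdot v|\,U\d p\d n=\frac1{12}\big(|\cdot|^3*h\big)(v),\qquad\int h\psi\d v=\|U\|_{L^2}^2 .
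\end{equation}
The last quantity is a multiple of $\|h\|_{\dot H^{-3}}^2$. Set $\mathcal D_w(h)=-\int h(v)\,\C[\psi](v,w)\d v$.

\begin{propo}\label{prop:coer}
If $h\in\widehat\X$ is real and $\int h|v|^2\d v=0$, then for every $w\in\R^3$ and every odd measurable $\epsilon:\Sp\to[-1,1]$,
\begin{equation}\label{coer}
\mathcal D_w(h)\ge\theta\int_{\Sp}\int_\R\epsilon(n)\,(p-n\cdot w)\,U(n,p)^2\d p\d n .
\end{equation}
\end{propo}

\begin{proof}
The hypotheses are invariant under translations, so we take $w=0$. Both sides are continuous on $\widehat\X$. We may therefore assume that $h$ is a finite sum of real orthonormal spherical harmonics $Y$ with coefficients in $C_c^\infty(0,\infty)$. Then $H_Y(s)=\int|v|^sYh\d v$ is entire and decays rapidly in vertical strips. Let $\tilde U(n,s)=\int_0^\infty U(n,p)p^{s-1}\d p$. By Funk--Hecke, its component on $Y$ is
\[
\tilde U_Y(s)=\frac{a_\ell(s+1)H_Y(s+1)}{s(s+1)},\qquad\Re s>0,
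\]
where $\ell$ is the degree of $Y$. Up to an affine function, $\psi=4\int_{\Sp}\int_0^\infty(n\cdot v-p)_+U\d p\d n$. We insert
\[
(x-p)_+=\frac1{2\pi i}\int_{\Re s=3/2}\frac{x_+^s\,p^{1-s}}{s(s-1)}\d s
\]
and use Funk--Hecke and \eqref{symbol}. The result is
\[
\mathcal D_0(h)=-\frac1{\pi i}\sum_Y\int_{\Re s=3/2}\frac{a_\ell(s)m_\ell(s)}{s(s-1)}H_Y(s+1)\,\tilde U_Y(2-s)\d s .
\]
Now move the contour to $\Re s=1$, where $\tilde U_Y(2-s)=\overline{\tilde U_Y(s)}$. The pole at $s=1$ contributes half its residue:
\[
\mathcal D_0(h)=\frac1\pi\sum_Y\int_\R c_\ell(\tau)|\tilde U_Y(1+i\tau)|^2\d\tau-\frac12\sum_Ya_\ell(1)a_\ell(2)m_\ell(1)H_Y(2)^2 .
\]
In the last sum, $H_Y(2)=0$ for $\ell=0$, $m_1(1)=0$, and $a_\ell(1)a_\ell(2)=0$ for $\ell\ge3$. For $\ell=2$ we have $a_2(1)a_2(2)>0$ and $m_2(1)\le\sqrt{(1+\gamma^2)/2}+4\beta/15-1<0$. So this sum may be dropped.

Let $U^\pm$ be the even and odd parts of $U$ in $n$. Taking norms in $L^2(\Sp)$, we obtain from Proposition \ref{prop:symbol} and Plancherel's theorem
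\[
\mathcal D_0(h)\ge\frac{2\theta}\pi\int_\R\|\tilde U^+(1+i\tau)\|\,\|\tilde U^-(1+i\tau)\|\d\tau\ge4\theta\int_{\Sp}\int_0^\infty\epsilon\,p\,U^+U^-\d p\d n .
\]
Since $\epsilon$ is odd and $U(-n,-p)=U(n,p)$, this is the right-hand side of \eqref{coer}.
\end{proof}

\begin{propo}\label{prop:nonrad}
Let $\LL h=\zeta h$, where $0\neq h\in\widehat\X$ has zero spherical average. Then $\Re\zeta\le(3-\theta\m)/2<0$.
\end{propo}

\begin{proof}
Proposition \ref{prop:coer} applies to the real and imaginary parts $h_1,h_2$ of $h$. Take $\epsilon(n)=-\sgn(n\cdot w)$ and integrate against $G(w)$. Since $\int G\sgn(n\cdot w)\d w=0$ and $\int G|n\cdot w|\d w=\m/2$,
\[
\int G(w)\,\mathcal D_w(h_j)\d w\ge\frac{\theta\m}2\|U_j\|_{L^2}^2 .
\]
By \eqref{psi} and symmetrisation, $\int h_j\,v\cdot\nabla\psi_j=\frac32\|U_j\|_{L^2}^2$. Thus \eqref{weak} gives
\[
\Re\zeta\sum_j\|U_j\|_{L^2}^2=\sum_j\int\LL h_j\,\psi_j\d v\le\frac{3-\theta\m}2\sum_j\|U_j\|_{L^2}^2,
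\]
and Lemma \ref{lem:m} concludes the proof.
\end{proof}

\subsection{Radial eigenfunctions}
For $b>0$ let $\psi_b(v)=(1-b/|v|)_+$. Let $\overline\C[\psi](r,s)$ and $\nu_s(r)$ be the averages of $\C[\psi]$ and $|v-w|$ over $|v|=r$, $|w|=s$. The following is proved in Appendix \ref{appB}.

\begin{propo}\label{prop:kernel}
We have $\partial_r^2\big(rs\,\overline\C[\psi_b]\big)=-s\nu_s(b)\delta_{r=b}+S(r,s,b)$, where the function $S$ has the following properties.
\begin{enumerate}
\item If $\kappa\le1$, then $S\ge-\frac r9\,\mathbf 1_{r<b<s}$.
\item If $\kappa>1$, then $S\ge-\frac23(\kappa-1)\,b\,(s/r)^3\,\mathbf 1_{\beta^2r^2+s^2/2<b^2<r^2}$.
\end{enumerate}
\end{propo}

\begin{propo}\label{prop:rad}
If $h\in\widehat\X$ is radial and $\LL h=\zeta h$ with $\Re\zeta\ge0$, then $h=0$.
\end{propo}

\begin{proof}
Let $W(b)=\int h\psi_b\d v$; this function determines $h$. Since $h$ has zero mass, Taylor's formula gives $\int h\phi\d v=\int_0^\infty(r\phi)''W\d r$ for radial $\phi$. Also $v\cdot\nabla\psi_b=-b\,\partial_b\psi_b$. So \eqref{weak} becomes
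\[
(\zeta+\nu(b))W(b)+bW'(b)=\int_0^\infty k(b,r)W(r)\d r,\qquad k(b,r)=\int G(w)\frac{S(r,|w|,b)}{|w|}\d w .
\]
We write $kW$ for the right-hand side, and $k_-$ for the negative part of the kernel. By \eqref{dil}, the same equation with $\zeta=-1$ holds for
\[
W_0(b)=b\int_{|v|>b}\frac G{|v|}\d v>0 .
\]
Note that $W_0/b$ decreases and that $\int_0^\infty W_0=\m/2$.

\emph{First step: $W_0$ is a strict supersolution.} We use Proposition \ref{prop:kernel} and the upper bound on $\m$. If $\kappa\le1$, then $\beta\gamma>0.24$ and $k_-W_0\le\frac\m{18}W_0\le\frac13W_0$. If $\kappa>1$, then $S<0$ forces $b<r<b/\beta$ and $s<2\sqrt\gamma\,b$. Using $W_0(r)\le rW_0(b)/b$ and $(\kappa-1)\sqrt\gamma\le\beta/4$, we get
\[
k_-W_0\le\tfrac43(\kappa-1)\gamma^{3/2}\m\,W_0\le\tfrac{\sqrt2}3W_0 .
\]
Since $|k|=k+2k_-$, in both cases
\begin{equation}\label{super}
\nu W_0+bW_0'\ge|k|W_0+\tfrac1{20}W_0,\qquad\text{while}\qquad\nu|W|+b|W|'\le|k|\,|W| .
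\end{equation}

\emph{Second step: $|W|/W_0$ is bounded near $0$.} The function $F=(\zeta+\nu)h+\nabla\cdot(vh)$ equals $\Q_\alpha^+(h,G)+\Q_\alpha(G,h)$. As $\int|v'|^{-1}\d\sigma\le2/(\beta|u|)$, we have $F/|v|\in L^1$. Integration along characteristics gives $|h(v)|\le\int_0^\infty e^{-3t}|F(e^{-t}v)|\d t$, so $h/|v|\in L^1$. Since $h$ has zero mass, $|W(b)|\le b\int|h|/|v|$.

\emph{Third step: comparison.} From $\int_0^\infty b\psi_b\d b=|v|^2/6$ and $\C[|\cdot|^2]=-\beta\gamma|u|^3$ we find
\[
\int_0^\infty b\,k(b,r)\d b=(1-2\beta\gamma)\,r\nu(r).
\]
Proposition \ref{prop:kernel} gives $\int b\,k_-(b,r)\d b\le C_0r$ for some $C_0$. Choose $b_1$ such that $\beta\gamma\nu>1+C_0$ on $[b_1,\infty)$, and set
\[
A=\sup_{0<b\le b_1}|W|/W_0<\infty,\qquad\Phi=(|W|-AW_0)_+ .
\]
By \eqref{super}, $\nu\Phi+b\Phi'\le|k|\Phi$. Multiplying by $b$ and integrating yields $\int b(\beta\gamma\nu-1-C_0)\Phi\d b\le0$. Since $\Phi=0$ on $(0,b_1]$, it follows that $\Phi\equiv0$.

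Thus $V=AW_0-|W|$ is nonnegative, and \eqref{super} gives $\nu V+bV'\ge AW_0/20$. Integrating $(b^{\nu(b_1)}V)'$ and using that $W_0/b$ decreases, we get
\[
V\ge\frac{AW_0}{20(1+\nu(b_1))}\qquad\text{on }(0,b_1].
\]
By the definition of $A$, this forces $A=0$. Hence $W=0$.
\end{proof}

\subsection{Decay of the associated semigroup}
For $\xi\in\R^3$ let $\LL_\xi=\LL-i\xi\cdot v$, and set
\[
[f]_\eta=\sup_{t\ge0}e^{\eta t}\|f(t)\|_\X+\int_0^\infty e^{\eta t}\|f(t)\|_\Y\d t .
\]

\begin{theo}\label{theo:semi}
Each $\LL_\xi$ generates a $C_0$-semigroup on $\X$. There are $\eta,C,\xi_0>0$ such that $[e^{t\LL_\xi}h]_\eta\le C\|h\|_\X$ whenever $\xi=0$ and $h\in\widehat\X$, or $|\xi|\ge\xi_0$ and $h\in\X$.
\end{theo}

\begin{proof}
\emph{First step: splitting.} Write $\LL_\xi=\mathcal T_\xi+\mathcal K$, where $\mathcal T_\xi h=-\nabla\cdot(vh)-(\nu+i\xi\cdot v)h$ and
\[
\mathcal Kh=\int\mathcal K_v\,h(v)\d v,\qquad\mathcal K_v=\Q_\alpha^+(\delta_v,G)+\Q_\alpha^+(G,\delta_v)-|v-\cdot|\,G .
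\]
For fixed $\sigma$, the maps $w\mapsto v'$ and $v\mapsto v'$ have nonzero Jacobian almost everywhere. Hence $\mathcal K_v\in\X$, and by translation invariance $v\mapsto\mathcal K_v$ is continuous into $\X$.

Let $\delta=\beta\gamma/4$. We use the equivalent norm $\|\cdot\|$ with weight $\varpi=(R^2+|v|^2)^{q/2}$, where $R$ is so large that $v\cdot\nabla\varpi\le\delta\nu\varpi$. By dominated convergence,
\[
\limsup_{|v|\to\infty}\frac{\|\mathcal K_v\|}{\nu(v)\varpi(v)}\le1+m_0(q)\le1+m_0(2)=1-4\delta .
\]
On a large ball we approximate $\mathcal K_v$ uniformly by a partition of unity. This gives $\mathcal K=\mathcal A+\mathcal K'$, where
\[
\mathcal Ah=\sum_{j=1}^J\phi_j\int\chi_jh\d v,\qquad\phi_j\in\X,\quad\chi_j\in C_c(\R^3),\qquad\|\mathcal K'_v\|\le(1-2\delta)\nu(v)\varpi(v).
\]
For $\eta\le\delta\m/2$, the explicit semigroup of $\mathcal T_\xi$ satisfies
\[
e^{\eta t}\|e^{t\mathcal T_\xi}h\|+\big(1-\tfrac32\delta\big)\int_0^te^{\eta s}\|\nu e^{s\mathcal T_\xi}h\|\d s\le\|h\| .
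\]
By the Miyadera--Voigt theorem \cite[Section III.3]{EN}, $\mathcal B_\xi=\mathcal T_\xi+\mathcal K'$ generates a semigroup, given by a geometrically convergent Dyson series. Moreover $|e^{t\mathcal B_\xi}h|\le\bar h(t)$, where $\bar h$ is the same series formed with $\xi=0$, $|\mathcal K'_v|$ and $|h|$, and $[\bar h]_\eta\le C\|h\|$. As $\mathcal A$ is bounded, $\LL_\xi=\mathcal B_\xi+\mathcal A$ is also a generator.

\emph{Second step: $\xi=0$.} Since $\mathcal A$ has finite rank, $e^{t\LL}-e^{t\mathcal B_0}$ is compact. So $e^{t\LL}$ is quasi-compact, and so is its restriction to the closed invariant subspace $\widehat\X$. By Propositions \ref{prop:nonrad} and \ref{prop:rad}, this restriction has no eigenvalue with $\Re\zeta\ge0$. It therefore decays exponentially \cite[Section V.3]{EN}. After decreasing $\eta$, Duhamel's formula with respect to $\mathcal B_0$ gives the bound on $[e^{t\LL}h]_\eta$.

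\emph{Third step: large $\xi$.} For $t>0$ and $\phi\in\X$, the Riemann--Lebesgue lemma gives
\[
\int\chi_j\,e^{t\mathcal T_\xi}\phi\d v=\int\phi(v)\chi_j(e^tv)\,e^{-i(e^t-1)\xi\cdot v-\int_0^t\nu(e^sv)\d s}\d v\longrightarrow0\qquad(|\xi|\to\infty).
\]
Apply this to $\phi_i$ and to each $\mathcal K_v'$ in Duhamel's formula for $e^{t\mathcal B_\xi}\phi_i$. The majorant of the first step does not depend on $\xi$, so dominated convergence gives $\int\chi_je^{t\mathcal B_\xi}\phi_i\to0$. Consequently $\int_0^\infty e^{\eta t}\|\mathcal Ae^{t\mathcal B_\xi}\mathcal A\|\d t\to0$. For large $|\xi|$, the Dyson series for $\mathcal B_\xi+\mathcal A$ thus converges geometrically in $[\,\cdot\,]_\eta$, uniformly in $\xi$.
\end{proof}

\section{Local stability of the cooling state}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{weak}, $\int\LL h=0$ and $\int v\LL h=\int vh$. So $\LL$ acts on $\X/\widehat\X$ with eigenvalues $0,1,1,1$, and part (1) follows from Theorem \ref{theo:semi}.

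For part (2) take $\Lambda_0=1/\xi_0$, and let $\mathcal S(t)$ act as $e^{t\LL_\xi}$ on the mode $\xi$. The equation for $h=g-G$ is
\[
h(t)=\mathcal S(t)h(0)+\int_0^t\mathcal S(t-s)\Q_\alpha(h,h)(s)\d s .
\]
The zero modes of $h(0)$ and of $\Q_\alpha(h,h)$ lie in $\widehat\X$. From $|v'|^2\le|v|^2+|w|^2$ and Young's inequality in $\xi$,
\[
\|\Q_\alpha(f,h)\|_{\mathbb X}\le C\big(\|f\|_{\mathbb X}\|h\|_{\mathbb Y}+\|f\|_{\mathbb Y}\|h\|_{\mathbb X}\big).
\]
Define $[\,\cdot\,]_\eta$ now with $\mathbb X$ and $\mathbb Y$. By Theorem \ref{theo:semi}, the right-hand side of the equation has norm at most $C\|h(0)\|_{\mathbb X}+C[h]_\eta^2$, with the corresponding bound for differences. For small $\varepsilon$, the contraction principle gives existence, uniqueness and the stated estimate.

It remains to check the sign. We have $-\Q_\alpha^+(g,g)\le\Q_\alpha^+(g_+,g_-)+\Q_\alpha^+(g_-,g_+)$. Integrate the equation for the negative part $g_-$ against $\langle v\rangle^2$ and use that collisions do not increase energy. This gives
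\[
\frac{\mathrm d}{\mathrm dt}\iint g_-\langle v\rangle^2\d x\d v\le\big(2+C\|g\|_{\mathbb X}\big)\iint g_-\langle v\rangle^2\d x\d v,
\]
so $g_-=0$ by Gronwall's lemma.
\end{proof}

\appendix

\section{Proof of Proposition \ref{prop:symbol}}\label{appA}

In this appendix $\tau>0$ and
\[
t=\tau^2,\quad\mu=3+i\tau,\quad L=\ell(\ell+1),\quad N=\ell+\tfrac12,\quad l_\beta=\log\tfrac1\beta\le l_0=\log2\le l_\gamma=\log\tfrac1\gamma .
\]
We take $c_\pm=\theta$ for $\tau>2$, and
\begin{equation}\label{cpm}
c_+=\tfrac54\theta\,(0.71+0.025t),\qquad c_-=\tfrac54\theta\,(0.905-0.028t)\qquad\text{for }\tau\le2 .
\end{equation}
Then $c_+c_-\ge\theta^2$, by concavity in $t$ and the values at $t=0$ and $t=4$. Since $c_\pm\le0.905$, a bound $c_\ell\ge0.905$ is always sufficient. For $\ell\ge4$ we shall have $c_\ell\ge\theta$ for all $\tau$, and we check \eqref{cpm} separately.

The function $\theta$ is affine in $\gamma$ on $[0,\frac13]$ and on $[\frac13,\frac12]$. A lower bound for $c_\ell$ that is concave in $\gamma$ therefore only needs to be checked at the three \emph{nodes} $\gamma=\frac12,\frac13,0$, where $\kappa=\frac89,\frac98,2$. This reduces the proof to inequalities in one variable. Decimals are rounded in the safe direction.

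\subsection{A formula for the symbol}
Let $A=A_\ell=(\mu-1)a_\ell(\mu-2)$ and $M=M_\ell=A/a_\ell(\mu-1)$. The classical formula
\[
a_\ell(s)=\frac{\sqrt\pi\,2^{-s-1}\,\Gamma(s+1)}{\Gamma(1+\frac{s-\ell}2)\,\Gamma(\frac{s+\ell+3}2)}
\]
gives
\begin{equation}\label{AM}
A_0=1,\quad A_1=\frac{\mu-1}\mu,\quad A_\ell=\frac{\mu-\ell}{\mu+\ell-1}A_{\ell-2},\qquad
M=2\,\frac{\Gamma(\frac{\mu+\ell+2}2)\Gamma(\frac{\mu-\ell+1}2)}{\Gamma(\frac{\mu+\ell+1}2)\Gamma(\frac{\mu-\ell}2)} .
\end{equation}
In particular $|A_\ell|\le|A_{\ell-2}|\le1$.

Let $R$ be a polynomial of degree $\ell$ solving Jacobi's equation $(1-x^2)R''-2(\mu+x)R'+LR=0$. The ratios $w_k=R^{(k+1)}/R^{(k)}$ satisfy
\[
w_\ell=0,\qquad w_k=\frac{L-k(k+1)}{2(\mu+(k+1)x)-(1-x^2)w_{k+1}} .
\]
By descending induction, for $|x|\le1$ every denominator has imaginary part at least $2\tau$. Hence
\begin{equation}\label{cf}
0\le-\Im w_k\le\frac{L-k(k+1)}{2\tau},\qquad|\Re w_k|\le\frac{L-k(k+1)}{4\tau}.
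\end{equation}
We may thus normalise $R(0)=1$.

The function $J_\ell(\chi)=e^{-\mu\chi}R(\tanh\chi)$ solves the P\"oschl--Teller equation $J''=(\mu^2-L\cosh^{-2}\chi)J$. We have $-J_\ell'(0)=M_\ell$. Indeed, both sides equal $\mu$ for $\ell=0$, and both satisfy $M_\ell M_{\ell-1}=\mu^2-\ell^2$, because $J_\ell$ is a multiple of $(\ell\tanh\chi-\partial_\chi)J_{\ell-1}$.

Next, $p=P_\ell(\cosh y/\cosh\chi)$ satisfies $p_{\chi\chi}-p_{yy}=-Lp\cosh^{-2}\chi$ and equals $1$ on $y=\pm\chi$. So $\int_{-\chi}^\chi e^{\mu y}p\d y$ solves the same equation as $J_\ell$, with initial data $(0,2)$. It therefore equals $(J_\ell(-\chi)-J_\ell(\chi))/M$. Taking $\gamma=e^{-2\chi}$ and $r=\sqrt\gamma\,e^y$ gives $Mg_\ell(1+i\tau)=K[R(-z)-\gamma^\mu R(z)]$. Therefore $c_\ell=\sN-\sF-\sE$, where
\[
\tau\sN=\Im[M-KR(-z)],\qquad\tau\sF=-K\gamma^3\Im[\gamma^{i\tau}R(z)],\qquad\tau\sE=2\beta\Im[\beta^{i\tau}A].
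\]
Integrating \eqref{cf} for $k=0$ and using $z\le l_\gamma/2$, we get
\begin{equation}\label{Fgen}
\tau\sF\le K\gamma^{3-\varsigma}(\sin\vartheta)_+,\qquad\text{where }\varsigma=\frac L{8\tau}\ \text{ and }\ l_\gamma\tau\le\vartheta\le l_\gamma\tau\Big(1+\frac L{4t}\Big).
\end{equation}
For $\varsigma\le2$, the function $K\gamma^{3-\varsigma}$ is convex in $\gamma$.

\subsection{High degrees}
Malmst\'en's formula for $\log\Gamma$ gives, for $\Re w>0$,
\[
\Big|\log\frac{\Gamma(w+\frac34)}{\sqrt w\,\Gamma(w+\frac14)}\Big|=\Big|\int_0^\infty e^{-wy}\,\frac{1-\operatorname{sech}(y/4)}{2y}\d y\Big|\le\frac1{64(\Re w)^2}.
\]
With the reflection formula, \eqref{AM} then yields, for $\ell\ge5$,
\begin{equation}\label{Masy}
M=i\big(\tanh\tfrac{\pi\tau}2\big)^{\pm1}\sqrt{N^2-\mu^2}\;e^\epsilon,\qquad|\epsilon|\le\tfrac1{16}\big[(N-3)^{-2}+(N+3)^{-2}\big].
\end{equation}
Let $b=\Re\sqrt{N^2-\mu^2}$, so that $N^2=(b^2-t)(1+9/b^2)$ and $b^2\ge N^2-9+t$. Since $|\arg(N^2-\mu^2)|\le\arcsin(3/N)$, we have $|M|\le(1+1.5N^{-2})\Im M$.

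\smallskip
\emph{The case $\ell\ge5$, $\tau\le L/16$.} We use Bernstein's inequality $|P_\ell(\cos\vartheta)|\le(\frac\pi2N\sin\vartheta)^{-1/2}$, in the form given in \cite{Lor}. In the integral defining $g_\ell$ put $r^2=1-(1-\gamma^2)y$, so that $r\sin\vartheta=\beta\sqrt{y(1-y)}$. Jensen's inequality gives
\[
|g_\ell(1+i\tau)|\le\Big(\frac2{\pi\beta N}\Big)^{1/2}B\big(\tfrac34,\tfrac34\big)\Big(\frac{1+\gamma^2}2\Big)^{3/4}.
\]
By induction, $|a_\ell(2+i\tau)|^2\le1/((\ell+3)^2+t)$. The resulting bound for $|m_\ell+1|$ is convex in $\gamma$ and largest at $\gamma=\frac12$, where it is at most $1.345N^{-1/2}+1/(\ell+3)$. The function $\tau^{-1}\tanh(\pi\tau/2)\sqrt{N^2-9+t}$ decreases, so we may evaluate it at $\tau=N^2/16$. For $\ell\ge6$ this gives
\[
c_\ell\ge\Big(1-\frac{0.3}{N^2}\Big)\Big(1+\frac{256(N^2-9)}{N^4}\Big)^{1/2}\Big[1-\Big(1+\frac{1.5}{N^2}\Big)\Big(\frac{1.345}{\sqrt N}+\frac1{\ell+3}\Big)\Big].
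\]
For $6\le\ell\le20$ the smallest value is at $\ell=6$ and exceeds $0.807$. For $\ell\ge21$, with $y=N^{-1/2}<0.22$, the expression is at least $(0.894+6.78y^2)(1-1.345y-y^2)$. This decreases in $y$ and exceeds $0.801$ at $y=0.22$.

If $\ell\ge6$ and $\tau\le2$, then $\Im M/\tau\ge3$ and the bracket exceeds $0.33$, so $c_\ell\ge0.99$. For $\ell=5$ and $\tau\le2$ we have $\Im M/\tau\ge2.47$ and $|a_5(2+i\tau)|\le(1+t)/192$, whence $c_5\ge2.47\,(1-1.05\cdot0.6)>0.91$.

\smallskip
\emph{The case $\ell\ge6$, $\tau\ge L/16$.} On $[-1,0]$ write $R'/R=L/\omega$. By \eqref{cf},
\[
\Re\omega\ge6+2x-(1-x^2)\frac{L-2}{4\tau}>0,\qquad0<\Im\omega\le2\tau+\frac{L-2}{2\tau}.
\]
Hence $\Im R(-z)\le\iota$ with $\iota=1$. If $\ell=6$ and $\tau\le16$, then $\Re\omega\ge0.12\Im\omega$, and we may take $\iota=0.85>\max_{\vartheta\ge0}e^{-0.12\vartheta}\sin\vartheta$. Thus
\[
\tau c_\ell\ge\Im M-K\iota-K\gamma^{3-\varsigma}-2\beta|A| .
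\]
This is concave in $\gamma$, and the most restrictive node is $\gamma=\frac12$. By \eqref{Masy}, $\Im M\ge0.993b$. By \eqref{AM} for $\ell=6,7$, we have $|A|\le0.07\tau$. Also $2^\varsigma\le1+\frac32\varsigma$. So it suffices to show that
\begin{equation}\label{big}
0.993b-0.87\tau\ge\frac83\iota+\frac13+\frac L{16\tau}.
\end{equation}
At fixed $\tau$, the left side grows faster in $N^2$ than the right side, because $\partial b/\partial(N^2)=(2b+18t/b^3)^{-1}$ and $b<3\tau$. So only $\ell=6,7$ need checking.

For $\tau\le8$ both sides of \eqref{big} decrease in $\tau$. At $\tau=3.5,\ 5.5,\ 8$ the left side exceeds $3.82,\ 3.37,\ 3.11$ for $\ell=6$, and $4.7,\ 4.14,\ 3.74$ for $\ell=7$. This is enough on each of the intervals so determined. For $\tau\ge8$ the left side is at least $0.478\sqrt{b^2-t}$, which exceeds $2.97$ for $\ell=6$ and $3.45$ for $\ell=7$. There remains $\ell=6$, $\tau\ge16$, where the left side is increasing and exceeds $3.19$. This proves \eqref{big}.

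\subsection{Degrees four and five}
For $\ell\le5$, solving Jacobi's equation gives $R(x)=1+\sum_jr_j(x)/(\mu-j)$, where $j=\ell-1,\ell-3,\dots,1-\ell$. For $j\ge0$ one has $r_{\pm j}(x)=x(1\pm x)^jp_j(x)$, with
\[
\begin{array}{ll}
\ell=1:&p_0=1,\\[2pt]
\ell=2:&p_1=\frac32,\\[2pt]
\ell=3:&p_2=\frac{15}8,\quad p_0=\frac94(1-\frac53x^2),\\[2pt]
\ell=4:&p_3=\frac{35}{16},\quad p_1=\frac{45}{16}(1-\frac73x^2),\\[2pt]
\ell=5:&p_4=\frac{315}{128},\quad p_2=\frac{105}{32}(1-3x^2),\quad p_0=\frac{225}{64}(1-\frac{14}3x^2+\frac{21}5x^4).
\end{array}
\]
Since $M=\mu-R'(0)$,
\[
\sN=1+\sum_j\frac{n_j}{(3-j)^2+t},\qquad n_j=r_j'(0)+Kr_j(-z),\qquad\sum_jn_j=\frac L2(1-\kappa).
\]
The $n_j$ are polynomials in $z$. On $[\frac13,1]$, listed by decreasing $j$ and omitting the last, they are bounded below by $0.61$ for $\ell=2$; by $1.13,\ 0.61$ for $\ell=3$; by $1.6,\ 1.5,\ 0$ for $\ell=4$; and by $2.02,\ 2.41,\ -0.24,\ -0.18$ for $\ell=5$. Summation by parts gives the following bounds, all concave in $\gamma$:
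\begin{equation}\label{Nlow}
\begin{aligned}
\sN&=1-\tfrac{\ell(\kappa-1)}{9+t}&&(\ell=0,1),\\
\sN&\ge1+\tfrac{0.61}{4+t}-\tfrac{0.61+3(\kappa-1)}{16+t}&&(\ell=2),\\
\sN&\ge1+\tfrac{1.13}{1+t}+\tfrac{0.61}{9+t}-\tfrac{1.74+6(\kappa-1)}{25+t}&&(\ell=3),\\
\sN&\ge1+\tfrac{1.6}t+\tfrac{1.5}{4+t}-\tfrac{3.1+10(\kappa-1)}{36+t}&&(\ell=4),\\
\sN&\ge1+\tfrac4{1+t}-\tfrac{4+15(\kappa-1)}{49+t}&&(\ell=5).
\end{aligned}
\end{equation}

Let $\ell\in\{4,5\}$ and $\tau\ge L/16$. Then $|A_4|\le0.105\tau$ and $|A_5|\le0.083\tau$. Using $2^\varsigma\le1+\frac32\varsigma$ and $3^\varsigma\le1+4\varsigma$, the bound $K\gamma^{3-\varsigma}/\tau$ for $\sF$ is, at the three nodes, at most
\[
0.09+\frac{0.31+L/16}t,\qquad0.01+\frac{0.174+L/24}t,\qquad0 .
\]
We combine these with \eqref{Nlow} and \eqref{elem}, using $4/(1+t)\ge3.1/t$ for $\ell=5$. At the three nodes we obtain $0.803,\ 0.83,\ 0.68$ for $c_4$, and $0.82,\ 0.85,\ 0.69$ for $c_5$. If $\ell=4$ and $\tau\le2$, the first number improves to $0.9$, because then $\frac{1.5}{4+t}-\frac{1.99}{36+t}>0.1$.

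Finally, let $\ell=4$ and $\tau\le5/4$. The partial fractions give $\sF\le0.54/\tau+0.58/t$, and $\sE\le(1+t)/(12\tau)$. So $\sF+\sE\le1.6/t$, and $c_4\ge0.9\ge c_+$.

\subsection{Degrees at most three}
Here $0\le\arg A\le\pi/2$. For $\ell=1,2,3$, the pairs $(\Re A,\ \Im A/\tau)$ are
\[
\frac{(6+t,\ 1)}{9+t},\qquad\frac{(4+t,\ 3)}{16+t},\qquad\frac{(t+t^2,\ 30+6t)}{(9+t)(25+t)} .
\]
At the node $\gamma=0$, the two concave bounds used below reduce to \eqref{Nlow} minus $2\Im A/\tau$. By \eqref{elem} this is at least $0.55$, which exceeds $c_\pm$ at that node. Only the nodes $\frac12$ and $\frac13$ remain.

\smallskip
\emph{The case $l_\beta\tau\ge\pi$.} We have $\sin x\ge-0.2173x$ for $x\ge0$, and $\sin x\le0.1284x$ for $x\ge\pi$. With \eqref{Fgen}, this gives $\sE\le0.4346\,\beta l_\beta$ and $\sF\le0.148K\gamma^{8/3}l_\gamma$. Both bounds increase with $\gamma$. If $\kappa\le1$, then $\sN\ge1$ and $c_\ell\ge1-0.044-0.151$. If $\kappa>1$, then $\gamma<\sqrt2-1$ and $\sN\ge1-6(\kappa-1)l_\beta^2/\pi^2\ge0.972$, so $c_\ell\ge0.972-0.031-0.137$. In both cases $c_\ell>0.8$.

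\smallskip
\emph{The case $\tau\ge2$, $l_\beta\tau\le\pi$.} If $l_\beta\tau\ge\arg A$, then $\sE\le0$. Otherwise we use $\tan x\ge x$. In both cases
\[
\sE\le2\beta\big(\Im A/\tau-l_\beta\Re A\big)_+,
\]
which is convex in $\gamma$. At the nodes $\frac12$ and $\frac13$ this bound vanishes for $\ell\le2$, and is at most $0.107$ and $0.163$ for $\ell=3$. Since $\varsigma\le\frac34$, the bound $K\gamma^{3-\varsigma}/\tau$ at these nodes is at most
\[
\frac1{12}+\frac{0.334+0.038L}t\qquad\text{and}\qquad0.01+\frac{0.174+0.018L}t .
\]
For $\ell\le2$, \eqref{Nlow} now gives $c_\ell\ge0.81$. For $\ell=3$ we use $1.13/(1+t)\ge0.904/t$ and \eqref{elem}, and obtain $0.804$ and $0.809$ at the two nodes.

\smallskip
\emph{The case $\tau\le2$.} Let $\phi_a(l)=\cos l\tau+a\sin(l\tau)/\tau$. Then
\[
\sF=K\gamma^3\Big[\frac{\sin l_\gamma\tau}\tau+\sum_j\frac{r_j(z)\,\phi_{3-j}(l_\gamma)}{(3-j)^2+t}\Big].
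\]
By convexity in $t$,
\[
\frac{\sin l_0\tau}\tau\le0.694-0.05t,\qquad\phi_a(l_0)\le\bar\phi_a:=1-0.2t+a(0.694-0.05t).
\]
Let $\sF_*$ be the value of the formula for $\sF$ at $\gamma=\frac12$ after these replacements. We claim that $\sF\le2\gamma\sF_*$, term by term.

To see this, note that $|p_{|j|}(z)|\le p_{|j|}(\frac13)$, and that the functions $K\gamma^2l_\gamma$ and $K\gamma^2z(1\pm z)^{|j|}(1+al_\gamma)$ increase in $\gamma\in(0,\frac12]$. Here $a=3-j$ and $\pm$ is the sign of $j$. If $\gamma\ge0.13$, then $r_j(z)\ge0$ and $l_\gamma\tau<3\pi/2$. By Sturm comparison, $\phi_a(l)/(1+al)$ and $\sin(l\tau)/l$ decrease until they vanish, and they stay negative afterwards in this range. The claim follows. If $\gamma\le0.13$, the increasing functions above are less than $0.4$ times their values at $\frac12$. The claim then follows from $|\phi_a(l)|\le1+al$ and $\bar\phi_a\ge0.4(1+al_0)$.

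For $\sE$ we use the bound $2\beta\big(\Im A/\tau-\frac{\sin l_0\tau}{l_0\tau}\,l_\beta\Re A\big)$, which is convex in $\gamma$. For $0\le t\le4$ we obtain these upper bounds:
\[
\begin{array}{c|l|c|c}
\ell&\qquad\sF_*&\sE,\ \gamma=\frac12&\sE,\ \gamma=\frac13\\[2pt]\hline
0&0.232-\frac t{60}\rule{0pt}{12pt}&0&0\\[3pt]
1&0.193-\frac t{60}+\frac{0.693}{9+t}&-0.21&-0.10\\[3pt]
2&0.121-\frac t{60}+\frac{0.798}{4+t}+\frac{1.131}{16+t}&0.015&0.115-0.015t\\[3pt]
3&0.026-\frac t{60}+\frac{0.72}{1+t}+\frac{1.27}{9+t}+\frac{1.456}{25+t}&0.135&0.182
\end{array}
\]
We subtract $2\gamma\sF_*$ and the bound for $\sE$ from \eqref{Nlow}, and replace each fraction with a negative coefficient by its chord on $[0,4]$. At the nodes $\frac12$ and $\frac13$ respectively, this gives the lower bounds
\[
\begin{array}{lll}
\ell=0:&0.768+0.016t,&0.845,\\
\ell=1:&0.94,&0.906,\\
\ell=2:&0.728+0.026t,&0.715+0.026t,\\
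\ell=3:&0.664+0.0257t+\frac{0.41}{1+t},&0.635+0.0178t+\frac{0.65}{1+t}.
\end{array}
\]
All of them exceed \eqref{cpm}; for $\ell=3$ use the inequality of arithmetic and geometric means. This completes the proof.\qed

\section{Proof of Proposition \ref{prop:kernel}}\label{appB}

\subsection{The kernel}
We view a radial $\psi$ as a function of the speed. Set $\lambda=\gamma/\beta\in(0,1)$, so that $z=1/(1+2\lambda)$. After averaging over directions, the variables $X=v\cdot\omega$ and $Y=w\cdot\omega$ in \eqref{omega} are independent and uniform. Hence $rs\,\overline\C[\psi]=I(r,s)+I(s,r)$, where
\[
I(\rho,\sigma)=\frac12\int_{-\rho}^\rho\int_{-\sigma}^\sigma|Y-X|\,\psi(x)\d Y\d X-\rho\sigma\nu_\sigma(\rho)\psi(\rho),\qquad x^2=\rho^2-X^2+(\gamma X+\beta Y)^2 .
\]
From now on single integrals are taken at $Y=\sigma$, and we write
\[
X'=\gamma X+\beta\sigma,\quad x_\pm=\beta\sigma\pm\gamma\rho,\quad D=x\,\partial_Xx=\gamma X'-X,\quad\tilde\psi=\psi-\psi(\rho).
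\]
Note that $x^2=\rho^2+(1-\gamma^2)(\sigma-X)(X+z\sigma)$ there.

We have $|Y-X|\,\partial_\rho\psi(x)=\frac\rho\beta\sgn(Y-X)(\partial_X+\partial_Y)\psi(x)$. So the $\rho$-derivative of the first term of $I$ is
\[
\frac1{\beta^2}\int_{-x_-}^{x_+}\sgn(y-\rho)\,y\,\psi(|y|)\d y+\frac\rho\beta\int_{-\rho}^\rho\sgn(\sigma-X)\,\psi(x)\d X .
\]
We differentiate once more and use that $I$ vanishes on constants. This gives $\partial_\rho^2I=T-\rho\sigma\nu_\sigma\Delta\psi(\rho)$, while $\partial_\sigma^2I=P$ directly, where
\begin{align}
T&=\frac1\beta\int_{-\rho}^\rho\sgn(\sigma-X)\Big[\tilde\psi(x)+\frac{\rho^2\psi'(x)}x\Big]\d X-2\rho\sigma\nu_\sigma'(\rho)\psi'(\rho)\label{T}\\
&\quad+\sgn(\sigma-\rho)\frac{\gamma x_++\beta\rho}{\beta^2}\tilde\psi(x_+)-\frac{\gamma x_--\beta\rho}{\beta^2}\tilde\psi(|x_-|),\notag\\
P&=\int_{-\rho}^\rho\sgn(\sigma-X)\Big[\tilde\psi(x)+\frac{X'(X'-X)\psi'(x)}x\Big]\d X .\notag
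\end{align}
Thus $S=T(r,s)+P(s,r)$ for $\psi=\psi_b$, in which case $\psi'(x)=bx^{-2}\mathbf 1_{x>b}$.

Both $T$ and $P$ are linear functionals of $\psi'$. We isolate the contribution of the \emph{low range} $|x_-|<x<x_1:=\min(\rho,x_+)$, and call the remainders $T^\circ$ and $P^\circ$. The low range is parametrised by $d=\rho+X$. On it, $D>0$, $d\le(1-z)\sigma$, and
\[
x^2-x_-^2=(1-\gamma^2)\,d\,\big(2\rho+(1-z)\sigma-d\big)\ge2(1-\gamma^2)\rho d .
\]
The densities of $P$ and $T$ with respect to $\psi'(x)\d x$ are there
\begin{equation}\label{dens}
x_--\beta d+\frac{\beta X'^2}D\qquad\text{and}\qquad\lambda^2(x_--\beta d)+\frac{(D-\rho)^2}{\beta D}.
\end{equation}
So if $b\le x_1$ and the low range is not empty, then $P\ge P^\circ+bB$ and $T\ge T^\circ+\lambda^2bB$, where
\begin{equation}\label{low}
B=x_-\Big(\frac1{b\vee|x_-|}-\frac1{x_1}\Big)-\frac{(x_1-|x_-|)^2}{2(1+\gamma)\rho x_1}.
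\end{equation}

By homogeneity we take the two speeds to be $1$ and $a<1$. We write $T_f,P_f,B_f$ and $x_\pm=\beta a\pm\gamma$ in the fast case $(\rho,\sigma)=(1,a)$. We write $T_s,P_s,B_s$ and $y_\pm=\beta\pm\gamma a$ in the slow case $(\rho,\sigma)=(a,1)$. Then $|x_-|\le y_-$ and $a\le x_+\le y_+\le1$.

In the fast case, the symmetry $X\mapsto(1-z)a-X$ of $x$ gives
\begin{align}
P_f^\circ&=\beta\int_{-za}^a(a-X)^2\frac{\psi'(x)}x\d X+2a(\kappa-1)\big(\psi(1)-\psi(x_+)\big),\label{Pf}\\
T_f^\circ&=\frac1\beta\int_{-za}^a\Big[\tilde\psi(x)+\frac{\psi'(x)}x\Big]\d X+2\lambda^2za\big(\psi(1)-\psi(x_+)\big)-2a\Big(1-\frac{a^2}3\Big)\psi'(1).\label{Tf}
\end{align}
In the slow case, an integration by parts gives
\begin{equation}\label{Ps}
P_s=\big[y\tilde\psi(y)\big]_{y_-}^{y_+}+\beta\int_{-a}^a\Big[\tilde\psi(x)+\frac{X'^2\psi'(x)}x\Big]\d X .
\end{equation}
Let $u=\min(1,z/a)$ and $\omega=y_-/(b\vee y_-)$. The slow low range is empty if $a\le z$. Otherwise
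\begin{equation}\label{Bs}
B_s\ge\omega-y_-/a-\gamma(1-u),\qquad\gamma(1-u)\le\tfrac13 .
\end{equation}
For $b<a$, the quantities $P_s^\circ/b$ and $T_s^\circ/b$ are the limits of $P_s/b$ and $T_s/b$ as $b\uparrow a$.

\subsection{The case $r<b$}
If $r>s$, every term of \eqref{Tf} and \eqref{Ps} is nonnegative, so $S\ge0$. Now let $r=a$ and $s=1$. Inserting $a^2\ge2aD-D^2$ in \eqref{T} and integrating by parts, we get
\[
T_s\ge\lambda^2\delta+\frac{4a}\beta\psi(y_+)\ge0,\qquad\delta=\min\{(y_+-b)_+,2\gamma a\}.
\]
The last term of \eqref{Pf} is nonnegative if $\kappa\ge1$, and is at least $-\frac a9\mathbf 1_{b<1}$ otherwise. So it remains to show that $T_s$ dominates the low part of $P_f$ when $b<x_+$.

By \eqref{dens}, the density of that part is at least $-\beta(\lambda-za)$. Also
\[
x_+\big(\psi(x_+)-\psi(|x_-|)\big)\le\min\{x_+-b,2\beta a\}\le\delta/\lambda,\qquad\psi(y_+)\ge(\beta-\gamma)(1-a).
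\]
It therefore suffices that
\[
\frac{\lambda-za}{\lambda+a}\le\lambda^3+2(1-\lambda^2)(1-a).
\]
The left side is convex in $a$. At $a=0$ and $a=1$ the inequality reads $1\le2-2\lambda^2+\lambda^3$ and $\frac{2\lambda-1}{2\lambda+1}\le\lambda^3$, and both are true.

\subsection{The case $b<r<s$}
Here $r=a$, $s=1$, and we show that $S=T_s+P_f\ge0$. By \eqref{Pf} and \eqref{low},
\begin{equation}\label{Pf2}
\frac{P_f}b\ge\frac23za^3-\frac{2a}{\lambda+a}\cdot\frac{1-a}9-\lambda z-\mathbf 1_{a<\lambda}\,|x_-|\Big(\frac1{b\vee|x_-|}-\frac1{x_+}\Big).
\end{equation}
In $T_s^\circ/b$, the integral term is $\frac1\beta\int_{-u}^1(1-y+y^3)\d(X/a)$, with $y=a/x$. It is at least $1/\beta=1+\lambda$. For $u=1$ this follows from $y-y^3<\frac12$. For $u<1$ we have $y^{-2}=1+\eta^2$ with $0\le\eta\le\sqrt3\,u$, and
\[
y-y^3=\frac{\eta^2}{(1+\eta^2)^{3/2}}\le\frac\eta{\sqrt3+\eta}\le\frac u{1+u}.
\]
Adding the other terms of \eqref{T} and using \eqref{Bs}, we obtain
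\begin{equation}\label{Ts}
\frac{T_s}b\ge\lambda-\frac13+(1-a)-\frac{\lambda^2}3+\mathbf 1_{a>z}\Big[\frac{\lambda(1-a)}a+\lambda^2\Big(\omega-\frac{y_-}a\Big)\Big].
\end{equation}

Suppose first that $a\ge\lambda$ or $b>y_-$. Then the last terms of \eqref{Pf2} and \eqref{Ts} have a nonnegative sum. This is clear if $a\ge\lambda$. If $a<\lambda$ and $y_-<b<a$, then $a>z$ and $|x_-|\le\lambda y_-$, and it follows by adding
\[
(|x_-|-\lambda^2y_-)\Big(\frac1b-\frac1a\Big)\le\lambda(1-a)\qquad\text{and}\qquad|x_-|\Big(\frac1a-\frac1{x_+}\Big)\le\frac{\lambda(1-a)^2}a .
\]
Since $\lambda(1-z)\ge\frac23\lambda^2$ and $2z+\lambda^2\ge\frac54$, we conclude that
\[
S/b\ge\tfrac79(1-a)+\tfrac5{12}a^3-\tfrac13>0 .
\]

Suppose now that $a<\lambda$ and $b\le y_-$. Then \eqref{T} can be integrated exactly:
\[
\frac{T_s}b=\frac23+(1+\lambda)^2\Big[2-2\sqrt z\,F\Big(\frac a{\sqrt z}\Big)\Big],\qquad F(\eta)=\arctan\eta+\frac\eta{1+\eta^2}.
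\]
By \eqref{Pf2}, we need this to be at least $1+\lambda z+(1-a)/9$. Its derivative in $a$ is at most $-1$, so we may take $a=\lambda$, where $1+\lambda z+(1-\lambda)/9\le\frac43$. The function $F$ is concave, and we use the tangent bounds $F\le0.224+1.28\eta$ for $\lambda\le\frac12$ and $F\le0.965+0.336\eta$ for $\lambda\ge\frac12$. On each of these two intervals, the resulting lower bound for $(1+\lambda)^2[\cdots]$ is log-concave in $\lambda$ and exceeds $0.67$ at the endpoints. Hence $S\ge0$.

\subsection{The case $r>b\vee s$}
Here $r=1$, $s=a$ and $S=T_f+P_s$. With $\eta^2=za^2$, the first term of \eqref{Tf} equals
\[
bKa\Big(1-\frac{\arctan\eta}\eta+\frac1{1+\eta^2}\Big)\ge bKa\Big(1-\frac{2\eta^2}{3(1+\eta^2)}\Big).
\]
Since $K-2=2\lambda^2z$, it follows that
\[
\frac{T_f^\circ}b\ge\frac{2\lambda^2za}{b\vee x_+}-E,\qquad E=\tfrac23a^3(\kappa-1-za^2)_+\le\tfrac16z(1-\lambda)^2a,
\]
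where we used $\kappa-1\le z(1-\lambda)$. For $b\le x_+$ we add $\lambda^2B_f$ and get
\begin{equation}\label{Tf2}
\frac{T_f}b+E\ge\lambda^2z\quad(a\ge\lambda),\qquad\frac{T_f}b+E\ge\lambda^2\Big[\Big(1-\frac{|x_-|}b\Big)_+-2za\Big]\quad(a<\lambda).
\end{equation}

Let $b<a$. Then \eqref{Tf2} gives $T_f/b+E\ge\lambda^2(z-\omega)$. Using $x\ge a$ in the integral of \eqref{Ps} at $b=a$, together with \eqref{Bs}, we find $P_s/b\ge\omega+\gamma z-\frac23\beta$. As $\omega\ge\beta-\gamma=\frac{1-\lambda}{1+\lambda}$,
\[
\frac Sb\ge\frac56(1-\lambda)^2+\lambda^2z+\gamma z-\frac23\beta\ge\frac z6\big(1+\lambda-9\lambda^2+10\lambda^3\big)>0 .
\]

Let $a\le b<1$. Then \eqref{Ps} gives $P_s\ge\delta+\beta\int_{x>b}X'^2x^{-2}\d X$, with $\delta$ as above. Moreover $T_f+bE+\delta\ge0$. This needs proof only for $a<\lambda$ and $b<x_+$, where it follows from \eqref{Tf2}, $\delta\ge\lambda^2\min\{x_+-b,2\beta a\}$ and $x_+-|x_-|=2\beta a\ge2za$. Thus
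\[
S\ge\beta\int_{x>b}\frac{X'^2}{x^2}\d X-bE\ge-\tfrac23(\kappa-1)_+\,b\,a^3 .
\]
Finally, if $b^2\le\beta^2+a^2/2$, then $x>b$ for $0<X<a/\sqrt2$. The integral term is then at least $\beta^3a/(\sqrt2(1+\beta^2))\ge za/6\ge E$, so $S\ge0$. This completes the proof.\qed

\end{document}
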